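\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={145mm,240mm},centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\bZ{\mathbb Z}
\def\bQ{\mathbb Q}
\def\bC{\mathbb C}
\def\bA{\mathbb A}
\def\bP{\mathbb P}
\def\bE{\mathbb E}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\cG{\mathcal G}
\def\cT{\mathcal T}
\def\cS{\mathcal S}
\def\cO{\mathcal O}
\def\ep{\varepsilon}
\def\cond{\mathrm{cond}}
\def\Sw{\mathrm{Sw}}
\def\Fr{\mathrm{Fr}}
\def\Gal{\mathrm{Gal}}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Existence theorem for constructible sheaves]
{Existence theorem for constructible sheaves without a prescribed modulus}
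\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the trace functions of constructible $\ell$-adic complexes on a variety over a
finite field by their restrictions to curves. The singular locus is not given in advance: it is
enough that the ranks on curves are bounded and that the conductors grow slowly with the degree.
For surfaces our growth condition is optimal. The proof rests on an inverse theorem over a single
large finite field, which is uniform in the characteristic.
\end{abstract}

\maketitle

\section{Statement of main results}\label{intro}

Much of what is known about $\ell$-adic sheaves on a variety over a finite field of characteristic $p$
is obtained by restriction to curves, and Lefschetz theorems ensure that little is lost in this way.
The reverse problem is to recognize which data on curves come from the variety.
For smooth $X$, Deligne asked whether a compatible system of lisse sheaves on the curves of $X$
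(a {\em skeleton sheaf}) comes from a lisse sheaf as soon as its ramification is bounded by a fixed
divisor at infinity, the modulus \cite[Question 2.3]{EK}. Drinfeld \cite{Dr}, building on Wiesend
\cite{Wi}, settled the tame case. Kerz and Saito \cite{KeS2} settled the case of rank one for $p\ne2$,
after reducing it to surfaces by their Lefschetz theorem with modulus \cite{KeS1}. For $p=2$ see \cite{BKS}.

In this paper we solve the recognition problem for constructible sheaves of any rank, with no
modulus given. The sheaves on the curves may be singular anywhere, and no relation is imposed between
the positions of the singular points on different curves. The existence of a ramification divisor
is part of the conclusion.

\medbreak

Let $k$ be a finite field of characteristic $p\neq\ell$ and let $k_m\subset\bar k$ be its extension of degree $m$.
For a quasi-projective scheme $X\subset\bP^M_k$ put $\|X\|=\coprod_m X(k_m)$. By means of traces of Frobenius,
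the Grothendieck group of constructible \'etale $\Ql$-sheaves on $X$ embeds into the group of functions
$\|X\|\to\Ql$. We call its elements {\em trace functions}.

A {\em curve in $X$} is the normalization $C$ of a geometrically integral closed curve in some $X\otimes k_m$,
regarded as a variety over $k_m$. We write $\deg C$ for the degree of that closed curve and $\bar C$ for the smooth
compactification of $C$. A trace function $t$ on $C$ has a {\em generic part} $[V^+]-[V^-]$, where $V^\pm$ are
semisimple Galois representations of $k_m(C)$ with no common constituent. The {\em rank} of $t$ is
$\dim V^++\dim V^-$. A closed point $y\in\bar C$ is {\em regular} for $t$ if $y\in C$, the $V^\pm$ are
unramified at $y$, and $t=\tr V^+-\tr V^-$ at $y$ over all extensions of its residue field. Put
\[
\cond(t)=\sum_{y\in\bar C\text{ not regular}}\deg(y)\,\bigl(1+\Sw_y(V^+\oplus V^-)\bigr).
\]

The main theorem is the following.

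\begin{theo}\label{thm.main}
Let $X\subset\bP^M_k$ be quasi-projective of dimension $n\geq2$. Let $t:\|X\|\to\Ql$ be a function whose
restriction to each closed point and to each curve in $X$ is a trace function. Put
$\kappa(\delta)=\sup\{\cond(t|_C)\mid\deg C\le\delta\}$. The following are equivalent.
\begin{itemize}
\item[(1)] $t$ is a trace function on $X$.
\item[(2)] The ranks of the $t|_C$ are bounded and $\kappa(\delta)=O(\delta)$.
\item[(3)] The ranks of the $t|_C$ are bounded and $\kappa(\delta)=o(\delta^{n/(n-1)})$.
\end{itemize}
\end{theo}

For surfaces the growth condition in (3) cannot be weakened.

\begin{prop}\label{prop.sharp}
On $\bA^2_k$ there is a function $t$ as in Theorem \ref{thm.main}, with all ranks zero and
$\kappa(\delta)=O(\delta^2)$, which is not a trace function.
\end{prop}

Deligne's question is the special case in which the sheaves on the curves are lisse and a modulus is given.

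\begin{coro}\label{coro.Deligne}
On a smooth connected variety $X$ over $k$, a skeleton sheaf with bounded ramification comes from a lisse Weil sheaf.
\end{coro}

\begin{proof}
An irreducible Weil sheaf on a curve is a twist of an \'etale sheaf \cite[Prop.\ 4.3]{EK}. Sorting constituents
by the $\ell$-adic valuations of their Frobenius eigenvalues, and twisting, we reduce to a skeleton of \'etale sheaves.
Its traces satisfy (2) on each affine open subset of $X$. So they lie in a finite extension of $\bQ_\ell$, and on a
dense open subset they are the traces of $[W^+]-[W^-]$, with $W^\pm$ semisimple, lisse and without common constituent.
By \cite[Prop.\ 2.17]{Dr} some curve preserves the monodromy group of $W^+\oplus W^-$, whence $W^-=0$.
A skeleton sheaf which comes from a lisse sheaf on a dense open subset does so on $X$ \cite[Lem.\ 2.7, Prop.\ 2.14]{Dr}.
\end{proof}

We deduce Theorem \ref{thm.main} from a statement about one finite field and curves of one degree, in which
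exact compatibility is replaced by correlation. An Artin representation of a function field over a finite field
is {\em geometrically irreducible} if it stays irreducible over all constant field extensions. We set its trace
equal to zero at ramified points.

\begin{theo}\label{thm.inverse}
Fix $n\ge2$ and positive integers $d,e,\Delta$ with $\binom{d+n}{n}\geq 2n\Delta+3n+1$. There is a constant $c$ such that
the following holds for each $\ep>0$ and each finite field $F$ whose cardinality $q$ is large in terms of $n,d,e,\Delta,\ep$.

Let $t:F^n\to\bC$ satisfy $|t|\le1$. Assume that a proportion at least $\ep$ of all systems of $n-1$ equations
of degree $\le d$ over $F$ define a smooth geometrically irreducible curve $C$ for which
\[
\Bigl|\sum_{x\in C(F)}t(x)\,\overline{\tr\rho_C(\Fr_x)}\Bigr|\geq\ep q,
\]
where $\rho_C$ is a geometrically irreducible representation of the group of some Galois extension of $F(C)$ of
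degree $\le e$ with discriminant of degree $\le\Delta$. Then
\[
\Bigl|\sum_{x\in F^n}t(x)\,\overline{\tr\rho(\Fr_x)}\Bigr|\geq\frac\ep3\,q^n
\]
for a geometrically irreducible Artin representation $\rho$ of $F(x_1,\dots,x_n)$ of complexity $\le c$
(see Section \ref{review}) whose geometric monodromy group has order $\le e$.
\end{theo}

Theorem \ref{thm.general} below also allows families of sheaves with infinite monodromy, provided that they
depend on few parameters. We do not know whether this proviso is needed.

Theorem \ref{thm.inverse} is modeled on the low degree tests for polynomials \cite{RS}, \cite{AS}. From that subject we
also take the idea of correcting errors along random curves through prescribed points.
The proof is a tensor power argument. A curve cut out by equations of degree $d$ can be made to pass through about
$d^n$ general points, while the covers in question have only $\Delta$ moduli. We compare these two numbers
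by an estimate in the spirit of Yao's XOR lemma (Claim \ref{claim.xor}), which relies on Deligne's theory of weights
\cite{De1} and on Sawin's quantitative sheaf theory \cite{SFFK}.

\bigskip

\section{Review of quantitative sheaf theory and random curves}\label{review}

Fix an isomorphism $\Ql\simeq\bC$. Let $R$ be either $\bZ[1/\ell]$ or the field $k$. In Sections \ref{review} and
\ref{inverse}, $X$ is a closed subscheme of an affine space over $R$, with geometrically irreducible fibers and
with an \'etale map $\pi:X\to\bA^n_R$, $n\ge2$. We let $F$ run over the finite fields over $R$ and put $q=|F|$.
The word {\em bounded} and the symbols $O$, $\ll$ refer to constants independent of $F$, and $q$ is assumed large.
A function on $X$ has degree $\le c$ if it is the restriction of a polynomial of degree $\le c$.

We begin with the facts we need on complexity. This is an integer attached in \cite{SFFK} to a constructible complex
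on an affine space, and by extension by zero to one on a locally closed subvariety. It depends only on the pullback to $\bar F$.

\begin{theo}[{\cite[\S6]{SFFK}}]\label{thm.QST}
On affine spaces of bounded dimension the following hold.
\begin{itemize}
\item[(1)] The fibers of a fixed constructible complex defined over $R$ have bounded complexity. So do constant
sheaves on subvarieties given by boundedly many equations and inequations of bounded degree.
\item[(2)] Bounded complexity is preserved by tensor products, by Verdier duality, by $f^*$ and $Rf_!$ for polynomial
maps $f$ of bounded degree, and by passage to Jordan--H\"older constituents of perverse cohomology sheaves.
\item[(3)] A complex of bounded complexity has stalks and compactly supported cohomology of bounded dimension.
If it lives on $X_F$ or on an affine space, it is lisse outside the zero set of a non-zero function of bounded degree.
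\end{itemize}
\end{theo}

A function on $F$-points has {\em complexity} $\le c$ if it is the Frobenius trace of a complex of complexity $\le c$.
For $h:X(F)\to\bC$ put
\[
\mu(h)=q^{-n}\sum_{x\in X(F)}h(x),\qquad \|h\|_s=\mu(|h|^s)^{1/s}.
\]
The same symbols denote the product measure and its norms on $X(F)^j$. Unless another exponent is displayed,
\[
s=n/(n-1).
\]

\begin{defi}
Let $Y$ be $X_F$, or a smooth geometrically irreducible closed curve of bounded degree in $X_F$. A {\em simple sheaf
of complexity $\le c$} on $Y$ is a geometrically irreducible lisse sheaf of weight $0$ and complexity $\le c$ on a
dense open subset of $Y$ whose complement lies in the zero set of a non-zero function of degree $\le c$.
Its trace function is extended by zero. Two simple sheaves are {\em equivalent} if they are geometrically isomorphic
on a dense open subset.
\end{defi}

Let $\varphi,\varphi'$ be the trace functions of simple sheaves of bounded complexity on $Y$. They are bounded.
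If the sheaves are equivalent, then $\varphi$ and $\varphi'$ differ by a constant factor of modulus $1$ where both
sheaves are defined. By \cite{De1} and Theorem \ref{thm.QST},
\begin{equation}\label{eq.orth}
\Bigl|q^{-\dim Y}\sum_{x\in Y(F)}\varphi(x)\overline{\varphi'(x)}\Bigr|=
\begin{cases}1+O(q^{-1/2})&\text{if they are equivalent,}\\ O(q^{-1/2})&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{lem.decomp}
Let $g:X(F)\to\bC$ have bounded complexity. Then $g=g1_Z+\sum_i c_i\varphi_i$, where $\mu(1_Z)\ll q^{-1}$,
the $\varphi_i$ are the trace functions of boundedly many simple sheaves of bounded complexity, and $\sum_i|c_i|\ll\|g\|_1$.
\end{lem}

\begin{proof}
Take for $Z$ the zero set in Theorem \ref{thm.QST}(3) and decompose the cohomology sheaves on $X\setminus Z$ into
irreducible constituents. One which is not geometrically irreducible is induced from a constant field extension, so its
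trace on $F$-points is zero. The others are twists of sheaves of weight $0$, by \cite{La} (see \cite[Cor.\ 4.5]{EK}).
Collect equivalent terms. By \eqref{eq.orth}, $c_i=\mu(g\bar\varphi_i)+O(q^{-1/2}\sum_j|c_j|)$, which gives the last assertion.
\end{proof}

\medbreak

Next we introduce the curves. Fix $d\ge1$. Let $P$ be the space of polynomials of degree $\le d$ in $n$ variables and put
\[
\nu=\dim P=\binom{d+n}{n},\qquad T=T_d=P^{n-1}.
\]
For $a=(a_1,\dots,a_{n-1})\in T$ let $C_a\subset X$ be the zero scheme of the $a_i\circ\pi$. We call $a$ {\em good}
if the homogenized $a_i$ define a smooth curve in $\bP^n$ and $C_a$ is geometrically irreducible. The good locus is
constructible, and by Bertini's theorems \cite{Jo} it is dense in every fiber of $T$ over $R$. So all but a proportion
$O(q^{-1})$ of $T(F)$ is good. The ideal of a complete intersection is saturated, so for good $a$
\begin{equation}\label{eq.span}
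\{b\in P\mid b\circ\pi=0\text{ on }C_a\}=\langle a_1,\dots,a_{n-1}\rangle .
\end{equation}
We write $\bE_a$ for the average over all of $T(F)$, and put $\mu_a(h)=q^{-1}\sum_{x\in C_a(F)}h(x)$.

\begin{lem}\label{lem.variance}
For every $h:X(F)\to\bC$ we have $\bE_a\,\mu_a(h)=\mu(h)$ and
\[
\bE_a|\mu_a(h)-\mu(h)|^2\ll q^{-1}\|h\|_2^2,\qquad
\bigl(\bE_a|\mu_a(h)-\mu(h)|^s\bigr)^{1/s}\ll q^{-1/n}\|h\|_s .
\]
\end{lem}

\begin{proof}
For $y\in F^n$ the events $a(y)=0$ have probability $q^{1-n}$ and are pairwise independent. As the fibers of $\pi$ have
bounded size, this gives the mean and the variance. The map $h\mapsto(\mu_a(h)-\mu(h))_a$ has norm $\le2$ on $L^1$.
The last estimate follows by Riesz--Thorin interpolation.
\end{proof}

In particular, for bounded $h$ and fixed $\ep>0$,
\begin{equation}\label{eq.Cheb}
|\mu_a(h)-\mu(h)|\le\ep\quad\text{for all but a proportion $O(q^{-1})$ of the $a$.}
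\end{equation}

\begin{lem}\label{lem.Bertini}
Let $\cG$ be lisse of bounded complexity on the complement $U\subset X_F$ of the zero set of a non-zero function of bounded degree.
For all but a proportion $O(q^{-1})$ of the $a$, the tuple $a$ is good, $C_a$ meets $U$, and $\cG$ has the same geometric
invariants on $C_a\cap U$ as on $U$. In particular a simple sheaf of bounded complexity stays simple on $C_a$ for all but
a proportion $O(q^{-1})$ of the $a$.
\end{lem}

\begin{proof}
Let $f:\{(x,a)\mid x\in C_a\cap U\}\to T$ be the projection. By Theorem \ref{thm.QST} the sheaves $R^2f_!\cG^\vee$ and
$R^2f_!\Ql$ are lisse off a hypersurface of bounded degree. At a good $a$ their stalks are dual to the spaces of invariants
on $C_a\cap U$. By Bertini's irreducibility theorem the fundamental group of the geometric generic fiber of $f$ surjects onto
$\pi_1(U_{\bar F})$. This proves the first assertion. For the second apply it to $\cG\otimes\cG^\vee$, and recall that a pure lisse
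sheaf on a smooth curve is geometrically semisimple \cite[3.4.1]{De1}.
\end{proof}

For $x\in X(F)^j$ put
\[
\beta_j(x)=q^{j(n-1)}\,\mathrm{Prob}\bigl(a\text{ is good and }x_1,\dots,x_j\in C_a\bigr).
\]
The next lemma is the reason for our choice of $s$.

\begin{lem}\label{lem.density}
If $j\le\nu-n+1$, then $\|\beta_j\|_s\ll1$.
\end{lem}

\begin{proof}
Let $\gamma(x)$ be $q^j$ times the probability that $b\in P(F)$ vanishes at all $\pi(x_i)$. Then $\beta_j\le\gamma^{n-1}$,
so $\beta_j^s\le\beta_j\gamma$, and
\[
\mu(\beta_j\gamma)=\bE_a\bE_b\;1_{a\text{ good}}\cdot\#\{x\in C_a(F)\mid b(\pi(x))=0\}^{\,j}.
\]
By \eqref{eq.span} and B\'ezout's theorem this number of points is $O(1)$, unless $b$ lies in the span of the $a_i$.
In that event, which has probability $q^{n-1-\nu}$, it is $O(q)$. Hence $\mu(\beta_j\gamma)\ll1+q^{j+n-1-\nu}$.
\end{proof}

\bigskip

\section{Proof of the inverse theorem}\label{inverse}

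We keep the notation of the previous section and first treat an arbitrary family of functions with few parameters.

\begin{defi}
Let $c,N$ be positive integers. A {\em $(c,N)$-family} is a function $\theta_{a,z}(x)$ of
$(a,z,x)\in T(F)\times F^c\times X(F)$ such that $\theta$ and $\bar\theta$ have complexity $\le c$, $|\theta|\le c$,
and for each $a$ at most $cq^N$ of the functions $\theta_{a,z}$ are non-zero. A function on $C_a(F)$ {\em belongs to}
the family if outside at most $c$ points it equals $\sum_z c_z\theta_{a,z}$ with $\sum_z|c_z|\le c$.
\end{defi}

\begin{theo}\label{thm.general}
Fix $X,d,c,N$ with $\nu\geq2nN+n+1$. There is a constant $c'$ such that the following holds for each $\ep>0$ and all $q$
large in terms of $\ep$ and the fixed data. Let $t:X(F)\to\bC$ satisfy $|t|\le1$. Let $A\subset T(F)$ be a set of good
tuples of density $\ge\ep$. For $a\in A$ let $\cT_a$ be a simple sheaf of complexity $\le c$ on $C_a$, with trace function $\tau_a$.
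Assume that the $\tau_a$ belong to one $(c,N)$-family and that $|\mu_a(t\bar\tau_a)|\ge\ep$.
Then there is a simple sheaf $\cG$ of complexity $\le c'$ on $X_F$, with trace function $\varphi$, such that
\begin{itemize}
\item[(1)] the set of $a\in A$ for which $\cG|_{C_a}$ is simple and equivalent to $\cT_a$ has density $\geq q^{-1/2}$ in $T(F)$;
\item[(2)] $|\mu(t\bar\varphi)|\ge\ep/2$.
\end{itemize}
\end{theo}

\begin{proof}
For $a$ as in (1) we have $|\mu_a(t\bar\varphi)|\ge\ep-O(q^{-1})$. So (1) implies (2) by \eqref{eq.Cheb}.
We assume that no simple sheaf of complexity $\le c'$ satisfies (1) and derive a contradiction. All sheaves to which this
assumption will be applied have complexity bounded in terms of $X,d,c,N$, and this bound defines $c'$.

Extend $\tau_a$ by zero to $X(F)$, and put $\tau_a=0$ for $a\notin A$. Choose scalars $\omega_a$ of modulus $1$ with
$\omega_a\mu_a(\bar t\tau_a)\geq0$, and define
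\[
u(x)=q^{n-1}\,\bE_a\,\omega_a\tau_a(x).
\]
The function $u$ is bounded, and for every $g$
\begin{equation}\label{eq.u}
\mu(gu)=\bE_a\,\omega_a\mu_a(g\tau_a).
\end{equation}
Taking $g=\bar t$ gives $\mu(\bar tu)\ge\ep^2$. Hence
\begin{equation}\label{eq.ularge}
\|u\|_2\gg\ep^2 .
\end{equation}

\begin{claim}\label{claim.one}
If $g:X(F)\to\bC$ has bounded complexity, then
\[
\bigl(\bE_a|\mu_a(g\tau_a)|^s\bigr)^{1/s}\ll q^{-1/(2n)}\|g\|_s ,
\]
and likewise with $\bar\tau_a$ in place of $\tau_a$.
\end{claim}

Decompose $g$ as in Lemma \ref{lem.decomp}. We have $|\mu_a(g1_Z\tau_a)|\ll\mu_a(|g|1_Z)$. By Lemma \ref{lem.variance}
and H\"older's inequality, the $L^s$-norm of this in $a$ is
\[
\ll\mu(|g|1_Z)+q^{-1/n}\|g\|_s\le\bigl(\mu(1_Z)^{1/n}+q^{-1/n}\bigr)\|g\|_s\ll q^{-1/n}\|g\|_s .
\]
The number $\mu_a(\varphi_i\tau_a)$ is always $O(1)$. Apply our assumption to the dual of the sheaf underlying $\varphi_i$.
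Together with Lemma \ref{lem.Bertini} and \eqref{eq.orth} it shows that this number is $O(q^{-1/2})$ outside a set of
density $O(q^{-1/2})$. So its $L^s$-norm is $O(q^{-1/4})$. Since $\sum|c_i|\ll\|g\|_1\ll\|g\|_s$, the claim follows.
For $\bar\tau_a$ one does not dualize.

\begin{claim}\label{claim.xor}
Fix $j$. Let $v:X(F)^j\to\bC$ have bounded complexity and let each of $u_1,\dots,u_j$ be $u$ or $\bar u$. Then
\[
|\mu(v\cdot u_1\otimes\dots\otimes u_j)|\ll q^{-j/(2n)}\|v\|_s .
\]
\end{claim}

We use induction on $j$, the case $j=0$ being trivial. Say $u_j=u$; the other case is the same. For $x'\in X(F)^{j-1}$ put
$v_a(x')=\mu_a(v(x',\cdot)\tau_a)$. By Theorem \ref{thm.QST}, the functions $v_a$ and $v(x',\cdot)$ have complexity
bounded independently of $a$ and $x'$. By \eqref{eq.u} and the induction hypothesis the left side is
\[
\le\bE_a|\mu(v_a\cdot u_1\otimes\dots\otimes u_{j-1})|\ll q^{-(j-1)/(2n)}\bigl(\bE_a\|v_a\|_s^s\bigr)^{1/s}.
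\]
Apply Claim \ref{claim.one} to each $v(x',\cdot)$ and integrate the $s$-th powers over $x'$. This gives
$(\bE_a\|v_a\|_s^s)^{1/s}\ll q^{-1/(2n)}\|v\|_s$, and the claim follows.

\medbreak

Now put $h=nN+1$, so that $2h\le\nu-n+1$. On $X(F)^{2h}$ consider
\[
v(x)=q^{2h(n-1)}\,\bE_a\Bigl[1_{a\text{ good}}\prod_{i=1}^{2h}1_{C_a}(x_i)\sum_z\;\prod_{i\le h}\theta_{a,z}(x_i)
\prod_{i>h}\overline{\theta_{a,z}(x_i)}\Bigr].
\]
It has bounded complexity, and $|v|\ll q^N\beta_{2h}$. By Claim \ref{claim.xor} and Lemma \ref{lem.density},
\[
S:=\bE_a\,1_{a\text{ good}}\sum_z|\mu_a(\theta_{a,z}\bar u)|^{2h}
=\mu\bigl(v\cdot\bar u^{\otimes h}\otimes u^{\otimes h}\bigr)\ll q^{N-h/n}=q^{-1/n}.
\]
On the other hand the $\tau_a$ belong to the family, so \eqref{eq.u} gives
\[
\|u\|_2^2=\bE_a\,\omega_a\mu_a(\tau_a\bar u)\ll q^{-1}+\bE_a\,1_{a\text{ good}}\max_z|\mu_a(\theta_{a,z}\bar u)|
\le q^{-1}+S^{1/(2h)}.
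\]
For large $q$ this contradicts \eqref{eq.ularge}.
\end{proof}

\medbreak

It remains to put covers into a family. For good $a$, an {\em $(e,\Delta)$-cover} of $C_a$ is a Galois extension
of $F(C_a)$ of degree $\le e$ with discriminant of degree $\le\Delta$. Wild ramification is allowed. The point of the
next lemma is that the number of parameters does not involve the genus of $C_a$.

\begin{lem}\label{lem.Hurwitz}
Fix $X,d,e,\Delta$. There are a constant $c$ and, for large $q$, a $(c,\Delta+1)$-family with the following property.
Each geometrically irreducible representation of the group of an $(e,\Delta)$-cover of $C_a$ defines a simple sheaf of
complexity $\le c$, whose trace function belongs to the family.
\end{lem}

\begin{proof}
By noetherian induction we can stratify the good locus so that, after a finite radicial surjective base change of each stratum,
the curves $C_a$ have a smooth projective relative compactification. Let $\bar C\to T'$ be the disjoint union of these families.
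Then $T'(F)$ is the set of good tuples.

Let $M$ be the stack over $T'$ of triples $(Y,f,y)$ of the following kind: $Y$ is a smooth projective geometrically connected curve,
$f:Y\to\bar C$ is finite of degree $\le e$ and \'etale at the point $y$ of $Y$, and $\Omega_{Y/\bar C}$ has length $\le\Delta$.
The genus of $Y$ is bounded by the Hurwitz formula. So $M$ is open in a finite union of stacks of pointed stable maps, and it is
algebraic of finite type \cite[\S2]{AO}. An automorphism of $Y$ over $\bar C$ which fixes $y$ is trivial, over any base, because
$f$ is \'etale at $y$. Thus $M$ is an algebraic space.

First order deformations of $f$ with fixed target are classified by $\mathrm{Ext}^1(\Omega_{Y/\bar C},\cO_Y)$, since the cotangent
complex of $f$ is the torsion sheaf $\Omega_{Y/\bar C}$. This space has dimension $\le\Delta$. Hence the fibers of $M\to T'$ have
dimension $\le\Delta+1$, and they have $O(q^{\Delta+1})$ points over $F$.

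Stratify $M$ by affine schemes and embed the strata disjointly into $T\times\bA^c$ over $T$. If $(a,z)$ corresponds to $(Y,f,y)$ and
$x\in C_a(F)$, let $\theta_{a,z}(x)$ be the number of points of $Y(F)$ above $x$. In all other cases put $\theta_{a,z}(x)=0$.
This is the trace function of a fixed constructible sheaf over $R$. After enlarging $c$ it is a $(c,\Delta+1)$-family.

Consider an $(e,\Delta)$-cover with group $G$ and geometric subgroup $H$, and let $g\in G$ lie in the Frobenius coset of $H$.
The elements $\gamma$ of the absolute Galois group of $F(C_a)$ with image $g^{\deg\gamma}$ form an open subgroup. It defines a geometrically
connected cover $Y^g\to\bar C_a$, which over $\bar F$ is a component of the given cover. Above an unramified $x\in C_a(F)$ the curve
$Y^g$ has $|Z_H(g)|$ rational points if $\Fr_x$ is conjugate to $g$, and none otherwise. For large $q$ it has a rational point
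at which it is \'etale over $\bar C_a$, by the Weil bound. So it occurs in $M(F)$. The trace function of a representation of $G$ is, off the
branch points, a bounded combination of these point counts. Finally, the corresponding sheaf is geometrically a direct summand
of $f_*\Ql$ off the branch points. So it has bounded complexity.
\end{proof}

\begin{theo}\label{thm.Artin}
Fix $X,d,e,\Delta$ with $\nu\ge2n\Delta+3n+1$. Then the conclusion of Theorem \ref{thm.general} holds if the assumptions on complexity and
on membership in a family are replaced by the assumption that each $\cT_a$ comes from a geometrically irreducible representation of the group of an
$(e,\Delta)$-cover. Moreover the geometric monodromy group of $\cG$ has order $\le e$.
\end{theo}

\begin{proof}
The first assertion follows from Lemma \ref{lem.Hurwitz} and Theorem \ref{thm.general} with $N=\Delta+1$. Choose $a$ as in
Theorem \ref{thm.general}(1) for which Lemma \ref{lem.Bertini} holds for all $(\cG^\vee)^{\otimes i}$, $i\le e$. Let $V$ be a stalk of $\cG$ and let
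$H\subset\GL(V)$ be the geometric monodromy group on $C_a$, so $|H|\le e$. By Noether's bound the $H$-invariant polynomials on $V$
are generated in degree $\le e$. Hence they are fixed by every $\gamma$ in the geometric monodromy group of $\cG$.
They separate orbits, so $\gamma v\in Hv$ for all $v\in V$. As $V$ is not a finite union of proper subspaces, $\gamma\in H$.
\end{proof}

Theorem \ref{thm.inverse} is the case $X=\bA^n$ over $\bZ[1/2]$ and over $\bZ[1/3]$. Indeed, a twist of $\cG$ by a constant of modulus $1$
has finite monodromy. Discarding the tuples which are not good, and extending $\cG$ to its unramified locus, cause errors $O(q^{-1})$.

\bigskip

\section{Proof of the main theorem}\label{proof}

Changing the projective embedding changes the degrees of curves by bounded factors. Passing to a locally closed subscheme of $X$ creates
$O(\deg C)$ new non-regular points on a curve $C$.

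Assume (1) of Theorem \ref{thm.main}. Stratify $X$ by smooth affine varieties on which the sheaves defining $t$ are lisse. The ranks on curves are
then bounded, and all but $O(\deg C)$ points of $\bar C$ lie over a single stratum. By \cite[Prop.\ 3.9]{EK} the Swan conductors of a lisse sheaf along
curves are bounded by the pullback of one Cartier divisor at infinity, which has degree $O(\deg C)$. This proves (2), and (2) implies (3).

From now on we assume (3), with ranks $\le r$, and prove (1) by induction on the dimension. The hypothesis passes to locally closed subschemes,
since $n/(n-1)$ decreases with $n$. In dimension $\le1$ the conclusion follows from the assumption on points and curves alone.
So it suffices to show that $t$ is a trace function on a non-empty open subset of each component of dimension $n$. After shrinking $X$ and replacing $k$
by the field of constants, $X$ is as in Section \ref{review} with $R=k$. We write $q=|k_m|$, $K=k(X)$, and $G_K$ for the absolute Galois group.
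Since $\deg C_a\ll d^{n-1}$, there are integers $w(d)\geq1$ with
\begin{equation}\label{eq.w}
w(d)=o(d^n),\qquad\cond(t|_{C_a})\le w(d)\quad\text{for all $m$ and all good }a\in T_d(k_m).
\end{equation}

\begin{lem}\label{lem.through}
Fix $d$ with $2w(d)+1\le\nu-n$. There is a dense open $X_0\subset X$ with the following property. If $m$ is large and $Z\subset X(k_m)$ is
a $\Gal(k_m/k)$-stable set which meets $X_0$, then some good $a\in T_d(k_m)$ satisfies
\[
2w(d)<|Z\cap C_a|\ll1+q^{1-n}|Z|.
\]
\end{lem}

\begin{proof}
Put $j=2w(d)+1$. For $x\in X^j$ let $T_x\subset T$ be the linear space of those $a$ with all $x_i\in C_a$. Over the open set where the $\pi(x_i)$ impose
independent conditions on $P$, the $T_x$ form a vector bundle. It dominates $T$, because by \eqref{eq.span} every good $C_a$ contains such a tuple.
So there is a dense open $\Omega\subset X^j$ such that for $x\in\Omega(k_m)$ all but a proportion $O(q^{-1})$ of $T_x(k_m)$ is good.

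For such $x$, at least $n$ independent elements of $P$ vanish at the $\pi(x_i)$. By \eqref{eq.span} and B\'ezout's theorem, the common zero set in $X$ of all
these polynomials is finite of bounded size. Any other point of $X(k_m)$ lies on $C_a$ with probability $q^{1-n}$, for $a$ random in $T_x(k_m)$.
By Markov's inequality some good $a\in T_x(k_m)$ satisfies the upper bound. It remains to arrange that $Z^j$ meets $\Omega$.

Choose a non-zero function on $X^j$ which vanishes outside $\Omega$, say of degree $\le d_0$ in each variable. If $Z^j$ misses $\Omega$, then
restriction to $Z$ is not injective on functions of degree $\le d_0$, because its $j$-th tensor power is not injective. As $Z$ is Galois stable,
the kernel is defined over $k$. So we can take for $X_0$ the complement of the zero sets of the finitely many non-zero functions of degree $\le d_0$ defined over $k$.
\end{proof}

We keep this $X_0$ until the end of the section. The proof of the next lemma adapts Deligne's argument in \cite{De2} to the presence of non-regular points.

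\begin{lem}\label{lem.coeff}
The values of $t$ lie in a finite extension of $\bQ_\ell$.
\end{lem}

\begin{proof}
By induction $t$ is a trace function on $X\setminus X_0$. Let $m_0$ be large in terms of $X,r,\kappa,w$. Let $E$ be a finite extension of $\bQ_\ell$ containing
the values of $t$ on $\|X\setminus X_0\|$ and on $X(k_m)$ for $m\le m_0$. For $\sigma\in\Gal(\Ql/E)$ the function $t'=\sigma\circ t-t$ satisfies our hypotheses
with $2r,2\kappa,2w$. We show by induction on $m>m_0$ that its support $Z$ in $X(k_m)$ is empty. No constant below depends on $\sigma$.

We use Deligne's theorem that a semisimple lisse sheaf of bounded rank on a curve is determined by its characteristic polynomials at the points of degree
$O(\log B)$. Here $B\ge2$ bounds the genus, the number of points at infinity and the Swan conductor \cite[Thm.\ 5.1]{EK}. Let $f:\bA^1\to\bA^n$ be a
non-constant map given by polynomials over $k$ of degree $<m$. The components of $\pi^{-1}(f(\bA^1))$ have degree $O(m)$ and fields of constants
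of bounded degree. Their genera, and the conductors of $t'$ on them, are $O(m^2)$. Since $t'$ vanishes over all fields of degree $<m$, Deligne's theorem
shows that its generic parts on these components are zero. So $\pi^{-1}(f(\bA^1))$ contains $O(m^2)$ points of $Z$.

At least $q/2$ elements $z$ generate $k_m$ over $k$. For each of them $f(z)$ is uniformly distributed in $k_m^n$ when $f$ runs over all maps of degree $<m$.
Non-constant $f$ are at most $m$-to-one, and the constant ones have density $O(q^{-n})$. Averaging over $f$ gives $|Z|\ll m^3q^{n-1}$.

If $Z$ is not empty it meets $X_0$, and Lemma \ref{lem.through} gives a good $a$ with $2w(d)<|Z\cap C_a|\ll m^3$. As in Lemma \ref{lem.decomp}, on the regular
$k_m$-points of $C_a$ we have $t'=\sum c_i\varphi_i$ with inequivalent geometrically irreducible sheaves of weight $0$. Their ranks and conductors are bounded, so \eqref{eq.orth}
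holds for them by the Grothendieck--Ogg--Shafarevich formula. It gives $\sum|c_i|\ll m^3q^{-1}\sum|c_i|$. Hence all $c_i$ vanish, and no point of $Z\cap C_a$ is regular.
This contradicts $\cond(t'|_{C_a})\le2w(d)$.
\end{proof}

For a curve $C$ let $\chi_C=\tr V^+-\tr V^-$ be the character of the generic part of $t|_C$. By Lemma \ref{lem.coeff}, Chebotarev's theorem and the uniqueness of $V^\pm$,
the characters of all the $V^\pm$ take values in one finite extension of $\bQ_\ell$. After a further extension of degree $r!$ the representations themselves are
defined over it \cite[Lem.\ 2.7]{Dr}. Let $\cO$ be its ring of integers and $\lambda$ a uniformizer. Then $t$ takes values in $\cO$.

Fix $j\ge1$ and put $e=|\GL_r(\cO/\lambda^j)|$. Reducing lattices in $V^\pm$, we see that $\chi_C\bmod\lambda^j$ factors through a Galois extension of
degree $\le e$ which is unramified at the regular points. Its upper ramification breaks at $y$ are at most $\Sw_y(V^+\oplus V^-)$. By the
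conductor-discriminant formula, for $C=C_a$ this extension is an $(e,e\,w(d))$-cover.

\begin{prop}\label{prop.approx}
There are a finite quotient $G$ of $G_K$ and, for large $m$, conjugation invariant functions $g_m$ on the image in $G$ of the elements of degree $m$, such that
\begin{equation}\label{eq.cong}
t(x)\equiv g_m(\Fr_x)\mod\lambda^j
\end{equation}
for all but $o(q^n)$ points $x\in X(k_m)$, as $m\to\infty$.
\end{prop}

\begin{proof}
By \eqref{eq.w} we can choose $d$ so that Theorem \ref{thm.Artin} applies with $\Delta=e\,w(d)$. Let $c'$ be the resulting constant.
For $\alpha\in\cO/\lambda^j$ let $f$ be the indicator function of $\{t\equiv\alpha\}$ on $X(k_m)$. For good $a$ we have, outside $O(1)$ points,
\[
f|_{C_a}=\sum_ic_{a,i}\tau_{a,i}.
\]
Here the $\tau_{a,i}$ are the traces of at most $e$ inequivalent geometrically irreducible representations of the group of an $(e,\Delta)$-cover. We have
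$\eta\le|c_{a,i}|\le1$ for some $\eta>0$ depending only on $e$, because there are only finitely many groups of order $\le e$ and subsets of them.

Let $\cS_m$ be the set of equivalence classes of simple sheaves on $X_{k_m}$ of complexity $\le c'$, with finite geometric monodromy, whose trace function
satisfies $|\mu(f\bar\varphi)|\ge\eta/2$. By \eqref{eq.orth} its size is bounded. Choose representatives and put
\[
f'=f-\sum_{\cS_m}\mu(f\bar\varphi)\,\varphi .
\]
This function is bounded. Its correlation with any sheaf of complexity $\le c'$ whose class is in $\cS_m$ is $o(1)$, and $\mu(f'f)=\|f'\|_2^2+o(1)$.

We claim that $\|f'\|_2\to0$. Otherwise $\|f'\|_2^2\ge\ep>0$ for infinitely many $m$. By \eqref{eq.Cheb}, most $a$ then have an index $i(a)$ with
$|\mu_a(f'\bar\tau_{a,i(a)})|\ge\ep/(3e)$. Apply Theorem \ref{thm.Artin} to a constant multiple of $f'$. We get $\cG$ with $|\mu(f'\bar\varphi)|\gg\ep$,
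whose restriction is equivalent to the sheaf of $\tau_{a,i(a)}$ for a set of $a$ of density $\ge q^{-1/2}$. For these $a$ we have $|\mu_a(f\bar\varphi)|\ge\eta-o(1)$.
By \eqref{eq.Cheb} the class of $\cG$ lies in $\cS_m$, a contradiction.

Next we show that $\bigcup_m\cS_m$ (over large $m$) is finite, as a set of representations of the absolute Galois group of $K\bar k$. Since $f$ is Galois invariant,
$\Gal(\bar k/k)$ permutes $\cS_m$. So there is $b$, independent of $m$, such that $\Gal(\bar k/k_b)$ fixes all its elements. If $\rho\in\cS_m$ has stabilizer
$\Gal(\bar k/k_{b(\rho)})$, then $b(\rho)$ divides $b$ and $m$. Being irreducible with finite image, $\rho$ extends to a representation $\tilde\rho$
of the absolute Galois group of $Kk_{b(\rho)}$ with finite image.

The branch divisor of $\tilde\rho$ is defined over $k_b$ and lies in the zero set of a non-zero function of degree $\le c'$. We may take this function over $k_b$,
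and then there are finitely many choices for it. So all $\tilde\rho$ are lisse on one dense open $U\subset X_{k_b}$, where they have bounded complexity
by Theorem \ref{thm.QST}(2). By \eqref{eq.orth}, over one fixed large extension $k'$ of $k_b$ their trace functions are bounded and uniformly separated vectors in the
finite dimensional space $\bC^{U(k')}$. So there are finitely many of them (this packing argument is the one of \cite{FKM}).

Let $G$ be the group of a finite Galois extension of $K$ which contains $k_b$ and splits all $\tilde\rho$, for all $\alpha$. Then each $f$ is within $o(1)$ in $L^2$
of a function of $\Fr_x\in G$, where $\Fr_x$ is taken up to conjugation by the geometric subgroup. Let $g_m(\gamma)$ be an $\alpha$ for which the real part of this function
at $\gamma$ is largest, the same for geometrically conjugate $\gamma$. Then \eqref{eq.cong} holds outside $o(q^n)$ points. Since $t$ is Galois invariant, the same is true
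for all $G$-conjugates of $g_m$. For large $m$ they equal $g_m$, by Chebotarev's theorem.
\end{proof}

We now remove the exceptional points, on an open set which does not depend on $j$ except through ramification.

\begin{prop}\label{prop.exact}
There is a locally constant class function $\chi_j:G_K\to\cO/\lambda^j$ with the following property. Let $G_j$ be the smallest quotient of $G_K$ through which it
factors, and let $U_j\subset X_0$ be the unramified locus of $G_j$. Then $t(x)\equiv\chi_j(\Fr_x)$ for all $x\in\|U_j\|$.
\end{prop}

\begin{proof}
Let $G$ and $g_m$ be any data as in Proposition \ref{prop.approx}, and let $U\subset X_0$ be the unramified locus of $G$. We first show:
\begin{equation}\label{eq.all}
\text{for large $m$, \eqref{eq.cong} holds at every point of $U(k_m)$.}
\end{equation}
The set $Z\subset U(k_m)$ where it fails is Galois stable of size $o(q^n)$. If $Z$ is not empty, Lemma \ref{lem.through} gives a good $a$ with
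$2w(d)<|Z\cap C_a|=o(q)$. At the regular points of $C_a\cap U$, both sides of \eqref{eq.cong} are functions of the Frobenius class in a Galois cover
of bounded degree and genus. By the effective Chebotarev theorem, if they differ at one such $k_m$-point then they differ at $\gg q$ points.
So no point of $Z\cap C_a$ is regular. This contradicts \eqref{eq.w} and proves \eqref{eq.all}.

Next we compare different $m$. We use Hilbert irreducibility in the following form \cite[Thm.\ 2.15, Prop.\ 2.17]{Dr}. Given a quotient of $\pi_1(U)$ with an open
pro-$\ell$ subgroup and a finite set of closed points of $U$, there is a smooth curve mapping to $U$, to which these points lift, whose fundamental
group surjects onto the quotient. Take two points of coprime degrees and pass to the normalization of the image. We get a curve $C$ in $U$ which is defined over $k$.

Apply this to the image of $\pi_1(U)$ in $G\times\bZ/|G|$, the second coordinate being the degree. Then the geometric fundamental group of $C$ surjects onto the
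geometric subgroup of $G$. Let $G'$ be a finite quotient of the absolute Galois group of $k(C)$ through which both $\chi_C\bmod\lambda^j$ and the map to $G$ factor.
By \eqref{eq.all} and Chebotarev's theorem, for large $m$ the pullback of $g_m$ equals $\chi_C\bmod\lambda^j$ on the image in $G'$ of the elements of degree $m$.
So $g_m$ depends only on $m$ modulo $|G'|$, for large $m$. The $g_m$ therefore define a locally constant class function $\chi_j$ on $G_K$.

Finally apply \eqref{eq.all} to $G_j$ and $\chi_j$. For any $x\in U_j(k_m)$, the desired congruence holds at the image of $x$ in $U_j(k_{mi})$ for all large $i$.
Both sides are periodic in $i\ge1$, since $t$ is a trace function at each closed point. So it holds for $i=1$.
\end{proof}

By Chebotarev's theorem $\chi_{j+1}$ reduces to $\chi_j$. Thus $G_j$ is a quotient of $G_{j+1}$, and $U_{j+1}\subset U_j$.

\begin{prop}\label{prop.limit}
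The sequence $U_j$ is eventually constant, and $G_\infty=\varprojlim G_j$ has an open pro-$\ell$ subgroup.
\end{prop}

\begin{proof}
By purity $X_0\setminus U_j$ is a divisor. Let $n_j$ be the number of its components. We take $d=1$, so that the $C_a$ are inverse images of lines.
The incidence variety $\{(x,a)\mid x\in C_a\}$ is a vector bundle over $X$. So the pullback of the $G_j$-cover is ramified along the inverse image of each component.
These inverse images dominate $T_1$, because a general line meets any dense open subset of a hypersurface. Hence the cover is ramified at $n_j$ or more points of the
generic curve. This remains true over the algebraic closure of $k(T_1)$, since neither separable nor radicial base change affects whether a cover extends to an
\'etale cover. By spreading out it holds for all $a$ in a dense open subset of $T_1$. By Bertini's theorem we may shrink this subset so that each $a$ in it is good and $C_a\cap U_j$ has
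the full geometric monodromy in $G_j$.

Choose such an $a$ over $k_b$, with $b$ large and prime to $|G_j|$. Then the absolute Galois group of $k_b(C_a)$ surjects onto $G_j$, and $\chi_j$ pulls back to
$\chi_{C_a}\bmod\lambda^j$ by Proposition \ref{prop.exact}. By its minimality, $G_j$ is a quotient of the image of this Galois group in $\GL(V^+\oplus V^-)$.

It follows that the ramified points are not regular, so $n_j\le w(1)$. This proves the first assertion. It also follows that $G_j$ has a normal $\ell$-subgroup of index
at most $|\GL_r(\cO/\lambda)|$. The quotients of the $G_j$ by their largest normal $\ell$-subgroups therefore stabilize. This proves the second assertion.
\end{proof}

Put $U=\bigcap U_j$ and $\chi=\varprojlim\chi_j:G_\infty\to\cO$. Then $t(x)=\chi(\Fr_x)$ on $\|U\|$. It remains to see that $\chi$ is a virtual character.
By Hilbert irreducibility there is a curve $C$ in $U$ whose fundamental group surjects onto $G_\infty$. The pullback of $\chi$ is $\chi_C=\tr V^+-\tr V^-$.
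If $\gamma_0$ maps to $1$ in $G_\infty$, then $\chi_C(\gamma\gamma_0)=\chi_C(\gamma)$ for all $\gamma$. Matrix coefficients of non-isomorphic irreducible
representations are linearly independent, and $V^+$, $V^-$ have no common constituent. So $\gamma_0$ acts trivially on both.
Hence the $V^\pm$ are representations of $G_\infty$. They define lisse sheaves on $U$ whose difference has trace function $t$.
Theorem \ref{thm.main} is proved. \qed

\bigskip

\section{Optimality of the exponent for surfaces}\label{sharp}

We prove Proposition \ref{prop.sharp}. Here $q=|k|$. For a finite set $B\subset\bar k^2$, let $I_d(B)$ be the space of polynomials over $\bar k$ of degree $\le d$ which vanish on $B$.
For $x\in\bar k^2$ of degree $m$ divisible by $3$, a {\em window} in the Galois orbit of $x$ is a set of $m/3$ consecutive Frobenius conjugates.

\begin{lem}\label{lem.orbit}
Let $B_0\subset\bar k^2$ be finite and Galois stable. There is a Galois orbit, of size divisible by $3$ and disjoint from $B_0$, such that the evaluation map
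$I_d(B)\to\bar k^W$ has maximal rank for all $d$, all $B\subset B_0$ and all subsets $W$ of a window.
\end{lem}

\begin{proof}
Take $x$ at random in $k_m^2$, with $m$ large and divisible by $3$. With probability tending to $1$ it has degree $m$ and its orbit avoids $B_0$. The evaluation maps
are then surjective for $d\ge m+|B_0|$. By Galois symmetry it suffices to treat $W=\{x^{q^{i_1}},\dots,x^{q^{i_h}}\}$ with $0\le i_1<\dots<i_h<m/3$ and $h\le\dim I_d(B)$.

Choose $g_1,\dots,g_h\in I_d(B)$ with distinct leading monomials for the lexicographic order. The polynomial $\det\bigl(g_\alpha(x^{q^{i_\beta}})\bigr)$ in $x$ is non-zero, because
exactly one term of its expansion has the largest leading monomial. Its degree is $O(m^2q^{m/3})$. So it vanishes with probability $O(m^2q^{-2m/3})$.
There are $O(m2^{m/3})$ triples $(d,B,W)$ to consider, and the sum of these probabilities tends to $0$.
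\end{proof}

Apply the lemma repeatedly, each time with $B_0$ the union of the orbits already chosen. We get orbits $Z_1,Z_2,\dots$ with union $Z$. Let $g\ne0$ be a polynomial of degree $d$.
Some window of $Z_i$ contains at least a third of the zeros of $g$ in $Z_i$. Let $W_i$ be the set of zeros in this window. The map
$I_d(W_1\cup\dots\cup W_{i-1})\to\bar k^{W_i}$ kills $g$, so it is surjective. Hence $\sum|W_i|<\binom{d+2}2$, and $g$ has fewer than $3\binom{d+2}2$ zeros in $Z$.

Let $t$ be the indicator function of $Z$. The normalization of an integral plane curve of degree $d$ has $O(d^2)$ geometric points above $Z$ and at most $d$ at infinity.
So $t$ restricts to a trace function of rank $0$ and conductor $O(d^2)$.

Suppose that $t$ is a trace function. On a dense open set $U$ it is then given by a virtual representation of $\pi_1(U)$. Each line contains fewer than $9$ points of $Z$,
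so $|Z\cap k_m^2|\le9q^m$. By Chebotarev's theorem the virtual representation is zero, and $Z$ misses $U$. But $Z$ is infinite and meets every curve in a finite set,
so it is Zariski dense. This contradiction proves Proposition \ref{prop.sharp}. \qed

\bigskip

\begin{thebibliography}{SFFK}

\bibitem[AO]{AO} D. Abramovich, F. Oort, {\em Stable maps and Hurwitz schemes in mixed characteristics},
in: Advances in algebraic geometry motivated by physics, Amer. Math. Soc., 2001, 89--100.

\bibitem[AS]{AS} S. Arora, M. Sudan, {\em Improved low-degree testing and its applications}, Combinatorica {\bf 23} (2003).

\bibitem[BKS]{BKS} F. Binda, A. Krishna, S. Saito, {\em Bloch's formula for $0$-cycles with modulus and higher dimensional class field theory},
arXiv:2002.01856.

\bibitem[De1]{De1} P. Deligne, {\em La conjecture de Weil II}, Publ. Math. IHES {\bf 52} (1980).

\bibitem[De2]{De2} P. Deligne, {\em Finitude de l'extension de $\bQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie},
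Mosc. Math. J. {\bf 12} (2012).

\bibitem[Dr]{Dr} V. Drinfeld, {\em On a conjecture of Deligne}, Mosc. Math. J. {\bf 12} (2012); arXiv:1007.4004.

\bibitem[EK]{EK} H. Esnault, M. Kerz, {\em A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)},
Acta Math. Vietnam. {\bf 37} (2012); arXiv:1208.0128.

\bibitem[FKM]{FKM} \'E. Fouvry, E. Kowalski, Ph. Michel, {\em Counting sheaves using spherical codes}, Math. Res. Lett. {\bf 20} (2013); arXiv:1210.0851.

\bibitem[Jo]{Jo} J.-P. Jouanolou, {\em Th\'eor\`emes de Bertini et applications}, Progr. Math. {\bf 42}, Birkh\"auser, 1983.

\bibitem[KeS1]{KeS1} M. Kerz, S. Saito, {\em Lefschetz theorem for abelian fundamental group with modulus}, Algebra Number Theory {\bf 8} (2014).

\bibitem[KeS2]{KeS2} M. Kerz, S. Saito, {\em Chow group of $0$-cycles with modulus and higher dimensional class field theory},
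Duke Math. J. {\bf 165} (2016); arXiv:1304.4400.

\bibitem[La]{La} L. Lafforgue, {\em Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. {\bf 147} (2002).

\bibitem[RS]{RS} R. Raz, S. Safra, {\em A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP},
Proc. STOC 1997.

\bibitem[SFFK]{SFFK} W. Sawin, A. Forey, J. Fres\'an, E. Kowalski, {\em Quantitative sheaf theory}, J. Amer. Math. Soc. {\bf 36} (2023); arXiv:2101.00635.

\bibitem[Wi]{Wi} G. Wiesend, {\em A construction of covers of arithmetic schemes}, J. Number Theory {\bf 121} (2006).

\end{thebibliography}

\end{document}
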